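\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumptions}{The Assumptions}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RS}{\widehat{\mathbb{C}}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hyp}{\dim_{\mathrm{hyp}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{Stability of Equilibrium States for Rational Maps}
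\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the thermodynamical formalism of the geometric potential $-t\log\abs{f'}$, $t>0$, depends on a rational map $f$, with no assumption on the critical orbits. The positive part of the pressure is continuous on the whole space of rational maps of degree $d$, including the bifurcation locus. Wherever the pressure is positive, the pressure, the equilibrium state, and the entropy, Lyapunov exponent, and dimension of this state are locally H\"older continuous functions of $f$. We also compute the pressure in the parameter space of a holomorphic family with a marked point. As a consequence, for $0<t<2$ the integral means spectrum of the Mandelbrot set is the upper envelope of the spectra of the Julia sets of the parameters on its boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

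A chaotic dynamical system has a great many invariant measures, and the thermodynamical formalism selects a few of them, the equilibrium states, by a variational principle. Once an equilibrium state is known to exist and to be unique, one wants to know whether it survives a small change of the system. Under uniform expansion it does. The dynamics is then structurally stable, and D.~Ruelle showed that the pressure and the dimension of a conformal repeller depend real-analytically on the map \cite{Ru82}.

Critical points change the picture. Z.~Li \cite{Li18} used the Ruelle operator to construct a unique equilibrium state for each H\"older continuous potential and each expanding Thurston map. This includes the postcritically-finite rational maps without periodic critical points. His arguments rest on a finite Markov structure, which an arbitrarily small perturbation can destroy. Near a bifurcation one finds maps with parabolic points, Cremer points, and Siegel disks. The Julia set moves discontinuously, and its Hausdorff dimension jumps \cite{DSZ97}. On the boundary of the Mandelbrot set this dimension is less than $2$ on a dense set and equal to $2$ on a residual set \cite{Sh98}.

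In this paper, we prove that the equilibrium states of the geometric potential are nevertheless stable through every bifurcation, as long as the pressure is positive. We then use this to carry the formalism from the dynamical plane to parameter space.

We need a few definitions to state the results. Let $\Rat_d$ be the space of rational maps of degree $d\geq2$, and let $J(f)$ be the Julia set of $f\in\Rat_d$. For an $f$-invariant Borel probability measure $\nu$, we write $h_\nu$ for its entropy and $\chi_\nu=\int\log\abs{f'}\dd\nu$ for its Lyapunov exponent. The \emph{geometric pressure} is
\begin{equation}\label{eqPressure}
P(f,t)=\sup\{h_\nu-t\chi_\nu \mid \nu \text{ is $f$-invariant and carried by } J(f)\},
\end{equation}
and a measure that attains the supremum is an \emph{equilibrium state}. We set $P^+=\max\{P,0\}$. For $t\geq0$, the pressure is positive exactly when $t$ is less than the \emph{hyperbolic dimension} $\hyp f$, which is the supremum of the Hausdorff dimensions of ergodic measures with positive entropy. The \emph{bifurcation locus} is the set of maps in $\Rat_d$ near which the Julia set does not move holomorphically.

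\begin{theorem}[Main Theorem]\label{thmMain}
Let $d\geq2$.
\begin{enumerate}
\item[(i)] The function $P^+$ is continuous on $\Rat_d\times[0,+\infty)$. If $f$ lies in the bifurcation locus and $t\geq0$, then
\[
\limsup_{g\to f}P(g,t)=P^+(f,t).
\]
\item[(ii)] Fix $t>0$. Each map $f$ in the open set $\{f\in\Rat_d\mid P(f,t)>0\}$ has a unique equilibrium state $\mu_{f,t}$. On this set, the following are locally H\"older continuous functions of $f$: the pressure $P(f,t)$, the measure $\mu_{f,t}$ with respect to the Wasserstein distance, and the entropy, the Lyapunov exponent, and the Hausdorff dimension of $\mu_{f,t}$.
\end{enumerate}
\end{theorem}

The second assertion of (i) shows that the truncation at $0$ cannot be removed. For example, $P(\cdot,t)$ is discontinuous at $z^2-2$ for each $t>1$. The theorem also locates the source of the jumps in dimension: they are carried by measures whose entropy tends to zero.

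\begin{cor}\label{corDim}
Let $g_k\to f$ in $\Rat_d$, and let $\nu_k$ be an ergodic measure of $g_k$. If $\inf_k h_{\nu_k}>0$, then $\limsup_k\dim\nu_k\leq\hyp f$.
\end{cor}

In the dynamical plane, the pressure is the growth rate of a weighted sum over the preimages of a point. Our second theorem evaluates the corresponding sum in parameter space. Let $(f_\lambda)_{\lambda\in\Omega}$ be a holomorphic family in $\Rat_d$ over a domain $\Omega\subseteq\C$, and let $a\colon\Omega\to\RS$ be holomorphic, for example a critical value. Put
\[
\xi_n(\lambda)=f_\lambda^n(a(\lambda)).
\]
The \emph{activity locus} $\Act$ is the set of parameters near which $\{\xi_n\}$ is not a normal family.

\begin{theorem}\label{thmParam}
Let $U$ be an open set with compact closure in $\Omega$, such that $\Act\cap U$ is nonempty and dense in $\Act\cap\overline U$. Then for each $t\in(0,2)$,
\[
\lim_{n\to+\infty}\frac1n\log\Big(1+\int_U\abs{\xi_n'(\lambda)}^{2-t}\dd^2\lambda\Big)=\max_{\lambda\in\Act\cap\overline U}P^+(f_\lambda,t).
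\]
\end{theorem}

The integral equals the integral, over $w\in\RS$, of the sum of $\abs{\xi_n'(\lambda)}^{-t}$ over the solutions $\lambda\in U$ of $\xi_n(\lambda)=w$.

Now let $f_c(z)=z^2+c$, let $M$ be the Mandelbrot set, and let $\Psi$ be the conformal map from $\{\abs w>1\}$ onto $\C\setminus M$ with $\Psi(w)/w\to1$ at infinity. The \emph{integral means spectrum} of $M$ is
\begin{equation}\label{eqBeta}
\beta_M(t)=\limsup_{\varrho\to1^+}\frac{\log\int_0^{2\pi}\abs{\Psi'(\varrho e^{i\vartheta})}^t\dd\vartheta}{-\log(\varrho-1)}.
\end{equation}
It describes the multifractal structure of the harmonic measure of $M$. For $c\in M$, the spectrum defined in the same way for the filled Julia set of $f_c$ is $\beta_c(t)=t-1+P(f_c,t)/\log2$ (see \cite{BMS03,PRS04}).

\begin{cor}\label{corM}
For each $t\in(0,2)$, the upper limit in \eqref{eqBeta} is a limit, and
\[
\beta_M(t)=t-1+\frac{1}{\log2}\max_{c\in\partial M}P(f_c,t)=\max_{c\in\partial M}\beta_c(t).
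\]
\end{cor}

We now compare these results with earlier work. For a single map, the geometric potential was studied by N.~Makarov and S.~Smirnov for $t<0$ and for non-recurrent maps \cite{MS00,MS03}, and by F.~Przytycki and J.~Rivera-Letelier under weak expansion hypotheses \cite{PR11}. Uniqueness of equilibrium states with positive exponent, given a conformal measure, is due to N.~Dobbs \cite{Do12}. See \cite{Pr18} for a survey. We derive what we need about a single map from our own operator, since our subject is the dependence on the map.

At $t=0$, the continuity of the Lyapunov exponent of the measure of maximal entropy goes back to R.~Ma\~n\'e \cite{Ma88}, and L.~DeMarco \cite{De03} showed that this function detects the bifurcation locus. Lower semi-continuity of $P^+$ is a standard consequence of A.~Katok's approximation by hyperbolic sets. Upper semi-continuity is the difficult direction, because $-t\chi_\nu$ is not upper semi-continuous in $\nu$ when $t>0$. For the dimension it has been obtained along restricted approaches to special maps \cite{Mc00,Ri01}. The closest earlier result is that of N.~Dobbs and M.~Todd \cite{DT23}, who proved continuity of equilibrium states for families of interval maps by means of Markov extensions. Related continuity results for surface diffeomorphisms are in \cite{BCS22}. We know of no earlier counterpart for general rational maps.

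The similarity between $M$ and Julia sets is known at Misiurewicz parameters \cite{Ta90}, and the dynamics at parameters typical for harmonic measure is well understood \cite{GS00,Sm00}. The lower bounds in Theorem~\ref{thmParam} and Corollary~\ref{corM} follow M.~Shishikura's method of transferring hyperbolic sets to parameter space \cite{Sh98}. The upper bounds are the new part. They have to account for all parameters, including those where no similarity is known. We do not treat $t<0$, we do not find the best H\"older exponents, and we do not locate the parameters that attain the maximum in Corollary~\ref{corM}.

Our main tool is a Banach space, independent of the map, that is built from all holomorphic disks in the sphere with bounded derivative. The disks need not be injective. A small disk therefore remains an admissible disk however often it passes through a critical point, and no control of the critical orbits is required. Several ideas here have antecedents. Atomic decompositions were applied to transfer operators in \cite{AS19}, norms defined by families of submanifolds in \cite{GL06}, and the subdivision of disks is modeled on Y.~Yomdin's theory \cite{Yo87}. The perturbation argument is in the spirit of \cite{KL99}. Uniqueness is obtained by differentiating the pressure, as in \cite{PU10,Li18}.

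\smallskip

The paper is organized as follows. Section~\ref{sctNotation} fixes notation, and Section~\ref{sctRational} records the results on rational maps that we quote. In Section~\ref{sctDisks}, we construct the Banach space and prove the main estimate, Proposition~\ref{propKey}. Section~\ref{sctAssumptions} lists the standing hypotheses, called \emph{the Assumptions}. In Section~\ref{sctExistence}, we establish a spectral gap and identify the equilibrium state. Theorem~\ref{thmMain} and Corollary~\ref{corDim} are proved in Section~\ref{sctStability}, and Theorem~\ref{thmParam} and Corollary~\ref{corM} in Section~\ref{sctParameter}.

\section{Notation}\label{sctNotation}

The Riemann sphere $\RS$ carries the path metric $\sigma$ of curvature $1$, with open balls $B(x,\rho)$ and area measure $A$. Euclidean disks in $\C$ are denoted by $D(\zeta,\rho)$, with $D_\rho=D(0,\rho)$, and Lebesgue measure on $\C$ by $\mathrm{d}^2\zeta$. For a holomorphic map $g$, the symbol $\abs{g'}$ is the norm of its derivative, taken in the Euclidean metric on plane domains and in the spherical metric on $\RS$.

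We use the metric $\dist(f,g)=\sup_z\sigma(f(z),g(z))$ on $\Rat_d$. The Wasserstein distance between two probability measures on $\RS$ is the supremum of the differences of their integrals of $1$-Lipschitz functions.

We write $C^2$ for $C^2(\RS)$, $\one_E$ for the indicator function of $E$, $\one$ for the constant function $1$, and $S_n\phi=\sum_{j=0}^{n-1}\phi\circ f^j$. Functions are complex-valued unless stated otherwise. The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Rational maps}\label{sctRational}

This section collects the known facts that we use. Let $f\in\Rat_d$.

A point $x\in J(f)$ is \emph{conical} if there are $\rho,C>0$ and sequences $n_k\to+\infty$ and $\rho_k\to0$ such that $f^{n_k}$ is injective on $B(x,\rho_k)$, the ratio of any two values of $\abs{(f^{n_k})'}$ on this ball is at most $C$, and its image contains $B(f^{n_k}(x),\rho)$. A compact set $X$ with $f(X)\subseteq X$ is \emph{expanding} if $\abs{(f^n)'}>1$ on $X$ for some $n$. Such a set lies in $J(f)$.

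\begin{theorem}\label{thmFacts}
Let $\nu$ be an ergodic $f$-invariant Borel probability measure on $\RS$.
\begin{enumerate}
\item[(i)] If $\nu$ is carried by $J(f)$, then $\chi_\nu\geq0$ and $h_\nu\leq2\chi_\nu$. Otherwise either $\nu$ is carried by an attracting cycle, or it is carried by rotation domains and $h_\nu=\chi_\nu=0$.
\item[(ii)] If $\chi_\nu>0$, then $\dim\nu=h_\nu/\chi_\nu$, and $\nu$-almost every point is conical.
\item[(iii)] Suppose $\chi_\nu>0$. For each continuous real function $\phi$, each $t\geq0$, and each $\epsilon>0$, there is an expanding set $X$ such that the topological pressure of $\phi-t\log\abs{f'}$ for $f|_X$ exceeds $h_\nu+\int\phi\dd\nu-t\chi_\nu-\epsilon$.
\end{enumerate}
\end{theorem}

Part (i) combines \cite{Pr93}, Ruelle's inequality, and the classification of Fatou components. For (ii), see \cite{Ma88} and \cite[Chapter~11]{PU10}. Part (iii) is Katok's theorem in the form of \cite[Theorem~11.6.1]{PU10}.

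By (i), the function $P(f,\cdot)$ is non-increasing, is Lipschitz with constant $\log\sup\abs{f'}$, and is at most $0$ on $[2,+\infty)$. Moreover, $P(f,0)=\log d$. We also recall that if an open set $B$ meets $J(f)$, then $f^k(B)\supseteq J(f)$ for all large $k$, and $\bigcup_kf^k(B)$ omits at most two points.

Expanding sets have the following standard shadowing property, obtained by composing local inverses, which contract in an adapted metric.

\begin{lemma}\label{lmShadow}
Let $X$ be an expanding set for $f$, and let $\eta>0$. There are $\rho>0$ and a neighborhood of $f$ in $\Rat_d$ with the following property. For each $g$ in this neighborhood, each $x\in X$, and each $n$, the map $g^n$ has an inverse branch $I_{g,x,n}$ on $B(f^n(x),\rho)$, depending holomorphically on $g$, such that
\[
\sigma\big(g^j(I_{g,x,n}(w)),f^j(x)\big)<\eta\qquad\text{for } w\in B(f^n(x),\rho),\ 0\leq j\leq n.
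\]
\end{lemma}

\begin{lemma}\label{lmLower}
If $\nu$ is ergodic with $\chi_\nu>0$, if $\phi$ is real and continuous, and if $t\geq0$, then
\[
\limsup_{n\to+\infty}\frac1n\log\int e^{S_n\phi}\abs{(f^n)'}^{2-t}\dd A\geq h_\nu+\int\phi\dd\nu-t\chi_\nu.
\]
\end{lemma}

\begin{proof}
Put $\psi=\phi-t\log\abs{f'}$, and take $X$ from Theorem~\ref{thmFacts}(iii). Choose $\eta$ so small that $\psi$ varies by less than $\epsilon$ on each ball $B(x,\eta)$, $x\in X$, and that the sums $\sum_{x\in E_n}e^{S_n\psi(x)}$ over suitable $(n,3\eta)$-separated sets $E_n\subseteq X$ grow at a rate within $\epsilon$ of the pressure on $X$. The images of the branches $I_{f,x,n}$, $x\in E_n$, are disjoint. By a change of variables, the integral of $e^{S_n\psi}\abs{(f^n)'}^2$ over each image is at least $c\,e^{S_n\psi(x)-\epsilon n}$. We sum over $x$ and let $\epsilon\to0$.
\end{proof}

\section{Holomorphic disks}\label{sctDisks}

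In this section, we construct a Banach space on which the Ruelle operators of all rational maps act, and we compare these operators. We fix $t\in(0,2)$ and $\kappa\in(0,2-t]$. All constants in this section depend only on $t$ and $\kappa$.

The \emph{Ruelle operator} of a nonconstant rational map $F$ is
\[
\LL_F\psi(z)=\sum_{w\in F^{-1}(z)}\psi(w)\abs{F'(w)}^{-t}.
\]
It satisfies $\int\LL_F\psi\dd A=\int\psi\abs{F'}^{2-t}\dd A$, so it is bounded on $L^1(A)$. Also $\LL_F^n=\LL_{F^n}$.

Let $g$ be a holomorphic map from a plane domain to $\RS$, and let $b$ be a bounded Borel function with compact support in that domain. Outside the countable set of critical values of $g$, we define
\[
[g,b](z)=\sum_{\zeta\in g^{-1}(z)}b(\zeta)\abs{g'(\zeta)}^{-t}.
\]
If $g$ is constant, we set $[g,b]=0$. Then $\int[g,b]\dd A=\int b\abs{g'}^{2-t}\dd^2\zeta$. For a function $\phi$ on $\RS$ and a conformal map $\theta$ between plane domains,
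\begin{gather}
\LL_F[g,b]=[F\circ g,b],\qquad \phi\cdot[g,b]=[g,(\phi\circ g)b],\label{eqRules}\\
[g\circ\theta,b]=\big[g,(b\abs{\theta'}^{-t})\circ\theta^{-1}\big].\label{eqChange}
\end{gather}

\begin{definition}
A \emph{disk} is a holomorphic map $\tau\colon D_2\to\RS$ whose \emph{size} $s(\tau)=\sup\abs{\tau'}$ is at most $1$. A \emph{bump} is a function $b\in C^2(\C)$ supported in $\overline{D_1}$ with $\norm b_{C^2}\leq1$. The function $[\tau,b]$ is then an \emph{atom}. We let $\BB$ be the space of all $\psi\in L^1(A)$ for which
\[
\norm\psi=\inf\Big\{\sum_i\abs{c_i}\,s(\tau_i)^\kappa \Bigm| \psi=\sum_ic_i[\tau_i,b_i]\Big\}
\]
is finite, where the infimum is over countable sums of atoms.
\end{definition}

An atom has $L^1(A)$-norm at most $\pi s(\tau)^{2-t}\leq\pi s(\tau)^\kappa$. So these series converge in $L^1(A)$, we have $\norm\psi_{L^1(A)}\leq\pi\norm\psi$, and $\BB$ is a Banach space, being a quotient of an $\ell^1$ space. If $T$ is bounded on $L^1(A)$ and $\norm{T[\tau,b]}\leq Ks(\tau)^\kappa$ for all atoms, then $\norm T\leq K$ on $\BB$.

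Rotations of the sphere act isometrically on $\BB$. After a rotation, a given disk $\tau$ satisfies $\tau(0)=0$, and is then a holomorphic function bounded by $\tan1<2$. In this coordinate we write $\dot\tau$ for its complex derivative. It is comparable in modulus to $\abs{\tau'}$, and all derivatives of $\tau$ are uniformly bounded on $D_{3/2}$.

We will repeatedly \emph{subdivide at a scale $\rho\in(0,1/4]$}. Fix a smooth $\omega\geq0$ with compact support in $D_{9/10}$ such that $\sum_{k\in\Z[i]}\omega(\zeta-k)=1$. Let $g$ be holomorphic on $D_2$, and let $b\in C^2(\C)$ be supported in $D_{5/4}$. For $p\in\rho\Z[i]$ put
\[
g_p(\zeta)=g(p+\rho\zeta),\qquad b_p(\zeta)=\omega(\zeta)\,b(p+\rho\zeta).
\]
At most $C\rho^{-2}$ of the $b_p$ are nonzero, and for these $g_p$ is defined on $D_2$. By \eqref{eqChange},
\begin{equation}\label{eqSub}
[g,b]=\rho^t\sum_p[g_p,b_p],\qquad\norm{b_p}_{C^2}\leq C\big(\norm b_{C^1}+\rho^2\norm b_{C^2}\big).
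\end{equation}
Fix a smooth $b_0\geq\one_{D_1}$ supported in $D_{5/4}$.

\begin{lemma}\label{lmBasic}
\begin{enumerate}
\item[(i)] $C^2\subseteq\BB$, and $\norm{\phi\psi}\leq C\norm\phi_{C^2}\norm\psi$ for $\phi\in C^2$ and $\psi\in\BB$.
\item[(ii)] For each ball $B(x,\rho)$ there is $\phi\in C^2$ with $\phi\geq\one_{B(x,\rho)}$ and $\norm\phi\leq C\rho^t$.
\item[(iii)] $\norm{[\tau,b_0]}\leq Cs(\tau)^\kappa$ for each disk $\tau$.
\item[(iv)] If $b$ is a bump with $\norm b_{C^1}\leq\delta$, then $\norm{[\tau,b]}\leq C\delta^{t/2}$ for each disk $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau(\zeta)=\zeta/2$ in a rotated coordinate. A function $\phi\in C^2$ supported in $\tau(D_1)$ equals $[\tau,(\phi\circ\tau)\abs{\tau'}^t]$. A partition of unity now gives $C^2\subseteq\BB$, and the bound in (i) follows from \eqref{eqRules}. For (ii) we may assume $x=0$ and $\rho\leq1/4$, and we take $\phi=C\rho^t[\tau,b]$ with $\tau(\zeta)=2\rho\zeta$ and a fixed bump $b\geq0$ that is positive on $\overline{D_{1/2}}$. For (iii), subdivide at scale $1/4$. For (iv), we may assume $\delta\leq1/16$. Subdividing at scale $\rho=\delta^{1/2}$ gives the bound $C\rho^{t-2}\delta=C\delta^{t/2}$.
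\end{proof}

The next lemma contains all the complex analysis in the construction.

\begin{lemma}\label{lmAtoms}
There are constants $C,\rho_0>0$ and $\alpha\in(0,1]$ with the following properties.
\begin{enumerate}
\item[(i)] For each atom $a=[\tau,b]$ and each $\rho\in(0,\rho_0]$ there is $a_\rho\in C^2$ with
\[
\norm{a-a_\rho}\leq C\rho^{t/2},\qquad\norm{a_\rho}_\infty\leq\rho^{-C},\qquad\abs{a_\rho}\leq[\tau,\abs b].
\]
Off the critical values of $\tau$, we have $a_\rho\to a$ pointwise as $\rho\to0$. If $b\geq0$, then $a_\rho\geq0$.
\item[(ii)] If $\tau,\widetilde\tau$ are disks with $\sup\sigma(\tau,\widetilde\tau)\leq\delta$, and $b,\widetilde b$ are bumps with $\norm{b-\widetilde b}_{C^1}\leq\delta$, then
\[
\norm{[\tau,b]-[\widetilde\tau,\widetilde b]}\leq C\delta^\alpha.
\]
\end{enumerate}
In particular, $C^2$ is dense in $\BB$, and the set of atoms is totally bounded in $\BB$.
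\end{lemma}

\begin{proof}
We work in the coordinate in which $\tau(0)=0$, and subdivide at a small scale $\rho$. Put $\eta=\rho^{2/\kappa}$. We consider only lattice points $p$ with $\abs p<1+\rho$. Call $p$ \emph{regular} if $\abs{\dot\tau(p)}\geq\eta$ and $\abs{\dot\tau/\dot\tau(p)-1}\leq1/10$ on $D(p,4\rho)$. Call $p$ \emph{flat} if it is not regular and $\abs{\dot\tau}\leq2\eta$ on $D(p,4\rho)$.

We claim that at most $C\log^3(1/\rho)$ points are neither regular nor flat. There are none if $\abs{\dot\tau}\leq2\eta$ on $D_{3/2}$. Otherwise, since $\dot\tau$ is bounded on $D_2$, Jensen's formula shows that its zeros $z_j$ in $D_{7/4}$ number at most $N=C\log(1/\rho)$. Write $\dot\tau=e^v\prod_j(\zeta-z_j)$ on $D_{7/4}$. The maximum principle on $D_2$ gives $\operatorname{Re}v\leq CN$, and $\operatorname{Re}v\geq-CN$ at some point of $D_{3/2}$. So $\abs{v'}\leq CN$ on $D_{3/2}$ by the Borel--Carath\'eodory inequality. If $p$ has distance at least $100N\rho$ from all $z_j$ and $\rho$ is small, then on $D(p,4\rho)$,
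\[
\abs{\ddot\tau/\dot\tau}\leq\frac{N}{96N\rho}+CN\leq\frac1{90\rho}.
\]
Such a point is regular or flat. At most $CN^3$ lattice points remain, which proves the claim.

\smallskip

(i) For flat $p$ we have $s(\tau_p)\leq C\eta$. So the terms of \eqref{eqSub} with non-regular $p$ have total norm at most
\begin{equation}\label{eqSingular}
C\rho^{t-2}\eta^\kappa+C\rho^t\log^3(1/\rho)\leq C\rho^{t/2}.
\end{equation}
Let $a_\rho$ be the sum of the remaining terms. For regular $p$, the map $\tau_p$ is injective on $D_4$, so $\rho^t[\tau_p,b_p]$ is a $C^2$ function bounded by $C\eta^{-t}$. If $\dot\tau(\zeta)\neq0$ and $\rho$ is small, then all $p$ within distance $\rho$ of $\zeta$ are regular. The assertions follow.

\smallskip

(ii) By Lemma~\ref{lmBasic}(iv), we may assume $\widetilde b=b$. We may also assume that $\delta$ is small. Define $\rho$ by $\delta=\rho^{1+2/\kappa+4/t}$, and subdivide both atoms at scale $\rho$. By Cauchy's estimate, the derivatives of $\tau$ and $\widetilde\tau$ differ by at most $C\delta\leq C\eta$ on $D_{3/2}$. So the points that are non-regular for $\tau$ contribute at most \eqref{eqSingular} to each of the two atoms.

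For regular $p$, the map $\theta=\tau_p^{-1}\circ\widetilde\tau_p$ is defined on $D_2$ and satisfies
\[
\abs{\theta(\zeta)-\zeta}\leq C\delta/(\rho\eta)=C\rho^{4/t}.
\]
Hence it is injective on $D_{3/2}$, and its first three derivatives are within $C\rho^{4/t}$ of those of the identity there. By \eqref{eqChange}, $[\widetilde\tau_p,b_p]=[\tau_p,\widehat b_p]$, where $\widehat b_p=(b_p\abs{\theta'}^{-t})\circ\theta^{-1}$. This function is supported in $D_1$, is bounded in $C^2$, and is within $C\rho^{4/t}$ of $b_p$ in $C^1$. By Lemma~\ref{lmBasic}(iv),
\[
\norm{[\widetilde\tau_p,b_p]-[\tau_p,b_p]}\leq C\rho^2.
\]
So the regular points contribute at most $C\rho^{t-2}\rho^2=C\rho^t$ to the difference. This proves (ii).

Finally, by the Arzel\`a--Ascoli theorem, the disks are totally bounded in the uniform metric and the bumps are totally bounded in $C^1$.
\end{proof}

\begin{prop}\label{propKey}
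Let $\Lambda\geq4$, and let $F,G$ be nonconstant rational maps with $\abs{F'}\leq\Lambda$ and $\abs{G'}\leq\Lambda$.
\begin{enumerate}
\item[(i)] $\LL_F$ is bounded on $\BB$, with $\norm{\LL_F}\leq C\Lambda^4$.
\item[(ii)] The essential spectral radius of $\LL_F$ is at most $\Lambda^\kappa$.
\item[(iii)] If $\dist(F,G)\leq\delta$, then for each $n\geq1$,
\begin{equation}\label{eqCompare}
\norm{\LL_F^n-\LL_G^n}\leq2\Lambda^{\kappa n}+C\Lambda^{5n}\delta^\alpha.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $[\tau,b]$ be an atom and $n\geq1$. If $s(\tau)\leq\Lambda^{-n}$, then $F^n\circ\tau$ is a disk of size at most $\Lambda^ns(\tau)$, so
\begin{equation}\label{eqSmall}
\norm{\LL_F^n[\tau,b]}\leq\Lambda^{\kappa n}s(\tau)^\kappa.
\end{equation}
For an arbitrary $\tau$, subdivision at scale $\Lambda^{-n}$ gives
\begin{equation}\label{eqLarge}
\LL_F^n[\tau,b]=\Lambda^{-tn}\sum_p[F^n\circ\tau_p,b_p].
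\end{equation}
This sum has at most $C\Lambda^{2n}$ terms, and each $F^n\circ\tau_p$ is a disk. We use \eqref{eqLarge} when $s(\tau)>\Lambda^{-n}$, in which case $s(\tau)^{-\kappa}\leq\Lambda^{2n}$. Taking $n=1$ gives (i).

By \eqref{eqLarge} and Lemma~\ref{lmAtoms}, the functions $s(\tau)^{-\kappa}\LL_F^n[\tau,b]$ with $s(\tau)>\Lambda^{-n}$ form a totally bounded set. Its closed absolutely convex hull is compact. By \eqref{eqSmall}, the image of the unit ball under $\LL_F^n$ lies within distance $\Lambda^{\kappa n}$ of this compact set. R.~Nussbaum's formula \cite{Nu70} states that the essential spectral radius is the limit of the $n$-th roots of the measures of non-compactness of these images. This gives (ii).

For (iii), note that $\dist(F^n,G^n)\leq\Lambda^n\delta$. If $s(\tau)\leq\Lambda^{-n}$, we apply \eqref{eqSmall} to both maps. Otherwise we compare the two sums \eqref{eqLarge} term by term, using Lemma~\ref{lmAtoms}(ii). The difference has norm at most $C\Lambda^{2n}(\Lambda^n\delta)^\alpha\leq C\Lambda^{5n}\delta^\alpha s(\tau)^\kappa$.
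\end{proof}

The first term of \eqref{eqCompare} does not tend to $0$ with $\delta$. It will suffice that it is exponentially smaller than $\norm{\LL_F^n}$.

\section{The Assumptions}\label{sctAssumptions}

The following hypotheses are in force throughout Section~\ref{sctExistence}.

\begin{assumptions}\quad
\begin{enumerate}
\item $t\in(0,2)$ and $\kappa\in(0,2-t]$, and $\BB$ is the corresponding space.
\item $f\in\Rat_d$ satisfies $\abs{f'}\leq\Lambda$, where $\Lambda\geq4$.
\item The spectral radius $r$ of $\LL=\LL_f$ on $\BB$ satisfies $r>\Lambda^\kappa$.
\end{enumerate}
\end{assumptions}

They place no restriction on the dynamics beyond positivity of the pressure.

\begin{lemma}\label{lmAssumptions}
Suppose that \textup{(1)} and \textup{(2)} hold and that $P(f,t)>0$. Then $r\geq e^{P(f,t)}$. In particular, \textup{(3)} holds if $\kappa$ is small enough.
\end{lemma}

\begin{proof}
We have $\int\abs{(f^n)'}^{2-t}\dd A=\int\LL^n\one\dd A\leq\pi\norm{\LL^n\one}$. An ergodic measure on $J(f)$ with $h_\nu-t\chi_\nu>0$ has $\chi_\nu>0$ by Theorem~\ref{thmFacts}(i). So the claim follows from Lemma~\ref{lmLower} with $\phi=0$.
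\end{proof}

\section{Existence and uniqueness}\label{sctExistence}

The goal of this section is the following description of the leading part of the spectrum. We first construct an eigenmeasure, then use it to bound the growth of disks, and finally study the spectrum on the circle of radius $r$. Constants may now depend on $f$.

\begin{theorem}\label{thmGap}
Under the Assumptions, $r=e^{P(f,t)}$. The number $r$ is an algebraically simple eigenvalue of $\LL$, and the rest of the spectrum lies in a disk of smaller radius. The spectral projection is $\Pi\psi=m(\psi)u$, where $u=\Pi\one$, $m\in\BB^*$, and $m(\one)=1$. There is a unique equilibrium state $\mu_{f,t}$. It is mixing, and
\[
\int\phi\dd\mu_{f,t}=m(\phi u)\qquad\text{for }\phi\in C^2.
\]
\end{theorem}

By Proposition~\ref{propKey}(ii), the spectrum of $\LL$ near the circle $\abs z=r$ consists of finitely many poles of the resolvent $R(z)=(z-\LL)^{-1}$, each of finite multiplicity. Let $k\geq1$ be the largest order of a pole on this circle. The operator $\LL$ is positive. So for $\abs z>r$, a continuous function $v$, and $\phi,\widetilde\phi\in C^2$ with $\abs\phi\leq\widetilde\phi$, the Neumann series gives
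\begin{equation}\label{eqDominate}
\Big|\int v\,R(z)\phi\dd A\Big|\leq\norm v_\infty\int R(\abs z)\widetilde\phi\dd A.
\end{equation}
Since $C^2$ is dense in $\BB$ and $\BB\subseteq L^1(A)$, the left side has a pole of order $k$ on the circle for some $v$ and $\phi$. Taking $\widetilde\phi$ constant, we see that $r$ itself is a pole of order $k$, and that the positive operator
\[
\Pi=\lim_{x\to r^+}(x-r)^kR(x)
\]
satisfies $\int\Pi\one\dd A>0$. We define
\[
m(\psi)=\int\Pi\psi\dd A\Big/\int\Pi\one\dd A.
\]
This is a positive functional on $\BB$ with $m(\one)=1$ and $m\circ\LL=rm$. Its restriction to $C^2$ is given by a Borel probability measure, which we also denote by $m$.

Elements of $\BB$ are defined only $A$-almost everywhere, and $m$ may be singular to $A$. The next lemma deals with this.

\begin{lemma}\label{lmMeasure}
In the following statements, $C$ depends only on $t$ and $\kappa$.
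\begin{enumerate}
\item[(i)] $m(B(x,\rho))\leq C\norm m\rho^t$ for all balls. In particular, $m$ is non-atomic.
\item[(ii)] Each atom $a=[\tau,b]$, defined pointwise, is $m$-integrable with $\int a\dd m=m(a)$. Moreover, $\int[\tau,b_0]\dd m\leq C\norm m\,s(\tau)^\kappa$.
\item[(iii)] $\int\LL\phi\dd m=r\int\phi\dd m$ for all Borel functions $\phi\geq0$. The support of $m$ contains $J(f)$.
\item[(iv)] For each $\psi\in\BB$ there is a unique $\psi^*\in L^1(m)$ with $m(\phi\psi)=\int\phi\psi^*\dd m$ for all $\phi\in C^2$. It satisfies $\norm{\psi^*}_{L^1(m)}\leq C\norm m\norm\psi$ and $(\LL\psi)^*=\LL(\psi^*)$, and $\psi^*\geq0$ if $\psi\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{lmBasic}(ii). So countable sets of critical values are $m$-null.

Suppose $b\geq0$, and let $a_\rho$ be as in Lemma~\ref{lmAtoms}(i). Then $0\leq a_\rho\leq a$, and $a_\rho\to a$ both in $\BB$ and $m$-almost everywhere. By Fatou's lemma $a$ is integrable, and by dominated convergence $\int a\dd m=m(a)$. By subdivision, the same holds for $[\tau,b_0]$, which gives the bound in (ii). For a general bump, $\abs{a_\rho}\leq[\tau,b_0]$, and dominated convergence applies again.

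If $\phi\in C^2$, then $\LL\phi$ is pointwise a finite combination of atoms, by \eqref{eqLarge}. Hence $\int\LL\phi\dd m=m(\LL\phi)=r\int\phi\dd m$. Both sides are finite measures in $\phi$, so the identity extends to Borel functions. It implies that
\begin{equation}\label{eqJacobian}
m(f(E))=r\int_E\abs{f'}^t\dd m
\end{equation}
whenever $f$ is injective on the Borel set $E$. In particular, $f$ maps null sets to null sets. If an open set meeting $J(f)$ were null, then its forward images would show that $m$ is carried by at most two points, contrary to (i).

For (iv), write $\psi=\sum_ic_ia_i$ as in the definition of $\BB$. By (ii), the same series converges in $L^1(m)$, and its sum $\psi^*$ has the required integrals and norm. The formula $(\LL\psi)^*=\LL(\psi^*)$ holds for atoms, and extends by continuity because of (iii). Positivity follows from that of $m$.
\end{proof}

We now measure how many disks are needed to describe the iterated image of a disk. This will rule out Jordan blocks, and it is also the main input for Section~\ref{sctParameter}.

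Let $Q_0=[-1/2,1/2]^2\subseteq\C$. For a dyadic subsquare $Q$ of $Q_0$ with center $\zeta_Q$ and side $\rho_Q$, we have $D(\zeta_Q,\rho_Q)\subseteq D_1$ and $D(\zeta_Q,2\rho_Q)\subseteq D_2$. For a holomorphic map $g\colon D_2\to\RS$, put $g_Q(\zeta)=g(\zeta_Q+\rho_Q\zeta)$. A finite partition of $Q_0$ into dyadic squares is \emph{admissible for $g$} if each $g_Q$ is a disk. Its \emph{weight} is $\sum_Q\rho_Q^t$, and we let $W_t(g)$ be the infimum of the weights of admissible partitions. Since $\abs{g'}\leq1/\rho_Q$ on $Q$,
\begin{equation}\label{eqWIntegral}
\int_{Q_0}\abs{g'}^{2-t}\dd^2\zeta\leq W_t(g).
\end{equation}

\begin{lemma}\label{lmGrowth}
There is a constant $C$ such that $W_t(f^n\circ\tau)\leq Cr^n$ for all disks $\tau$ and all $n\geq0$.
\end{lemma}

\begin{proof}
By Montel's theorem, there is $K$ such that each holomorphic map $D_1\to\RS\setminus J(f)$ has derivative at most $K$ on $\overline{D_{9/10}}$. So there is $C_0$ such that each $g$ with $\abs{g'}\leq K+1$ on $\overline{D_{9/10}}$ has an admissible partition of weight at most $C_0$. Fix $N$ with $r^N>2C_0$.

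We claim that there is $\eta>0$ such that each disk $\tau$ with $m(\tau(D_1))<\eta$ satisfies $\abs{(f^N\circ\tau)'}\leq K+1$ on $\overline{D_{9/10}}$. Otherwise there are disks $\tau_j$ violating this bound with $m(\tau_j(D_1))\to0$. We may assume that they converge to a disk $\tau$. If $\tau$ were nonconstant and $\tau(D_1)$ met $J(f)$, then the sets $\tau_j(D_1)$ would eventually contain a fixed open set meeting $J(f)$. This is impossible by Lemma~\ref{lmMeasure}(iii). So either $\tau$ is constant, or $f^N\circ\tau$ omits $J(f)$ on $D_1$. In both cases $\abs{(f^N\circ\tau)'}\leq K$ on $\overline{D_{9/10}}$, a contradiction for large $j$.

Fix a disk $\tau$. We construct admissible partitions for the maps $f^{jN}\circ\tau$, with weights $y_j$, starting from the trivial partition. Given the partition for $g=f^{jN}\circ\tau$, call one of its squares \emph{heavy} if $m(g_Q(D_1))\geq\eta$. We refine each square $Q$ by a rescaled admissible partition for $f^N\circ g_Q$. The latter can be chosen with weight at most $C_0$ if $Q$ is not heavy, and with weight at most a constant depending on $N$ in any case. Thus
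\begin{equation}\label{eqRenewal}
y_{j+1}\leq C_0y_j+C\sum_{Q\text{ heavy}}\rho_Q^t.
\end{equation}

The disks $D(\zeta_Q,\rho_Q)$ with $Q$ heavy have bounded overlap. Indeed, by Lemma~\ref{lmMeasure}(i), heavy squares satisfy $s(g_Q)\geq c$. If the disks of $Q$ and $Q'$ meet and $\rho_{Q'}\leq\rho_Q/3$, then $D(\zeta_{Q'},2\rho_{Q'})\subseteq D(\zeta_Q,2\rho_Q)$, so $s(g_{Q'})\leq\rho_{Q'}/\rho_Q$. Hence heavy squares whose disks meet have comparable sides, and their interiors are disjoint.

Since $\abs{g_Q'}\leq1$, we have $[g_Q,\one_{D_1}]\geq1$ on $g_Q(D_1)$, off a countable set. So for heavy $Q$, by \eqref{eqRules}, \eqref{eqChange}, and Lemma~\ref{lmMeasure}(iii),
\[
\eta\rho_Q^t\leq\rho_Q^t\int[g_Q,\one_{D_1}]\dd m=r^{jN}\int\big[\tau,\one_{D(\zeta_Q,\rho_Q)}\big]\dd m.
\]
Summing over $Q$ and using Lemma~\ref{lmMeasure}(ii), we turn \eqref{eqRenewal} into $y_{j+1}\leq C_0y_j+Cr^{jN}$. As $r^N>2C_0$, it follows that $y_j\leq Cr^{jN}$. For $n$ between consecutive multiples of $N$, we refine each square a bounded number of times.
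\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmGap}]
\emph{Step 1: The poles on $\abs z=r$ are simple.} Cover the sphere by finitely many sets $\tau(Q_0)$, where $\tau$ is a rotation of $\zeta\mapsto\zeta/2$. By \eqref{eqWIntegral} and Lemma~\ref{lmGrowth},
\[
\int\LL^n\one\dd A=\int\abs{(f^n)'}^{2-t}\dd A\leq Cr^n.
\]
So $\int R(x)\one\dd A\leq C/(x-r)$ for $x>r$, and therefore $k=1$. Thus $\Pi$ is the spectral projection for $r$. The function $u=\Pi\one\geq0$ satisfies $\LL u=ru$ and $m(u)=1$.

\smallskip

\emph{Step 2: An invariant measure.} Let $\mu=u^*m$. This is a non-atomic probability measure. By Lemma~\ref{lmMeasure}, for bounded Borel functions $\phi$ and $\psi$,
\begin{equation}\label{eqDual}
\int\phi\cdot(\psi\circ f)\dd\mu=\frac1r\int\psi\,\LL(\phi u^*)\dd m.
\end{equation}
So $\mu$ is invariant, and its conditional measures on the fibers of $f$ give a point $w$ the mass
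\[
p(w)=\frac{u^*(w)}{r\abs{f'(w)}^t\,u^*(f(w))}.
\]
Take a finite Borel partition into sets on which $f$ is injective. Its conditional entropy, given the preimage under $f$ of the Borel $\sigma$-algebra, is finite, is at most $h_\mu$, and equals $-\int\log p\dd\mu$. With $v=\log u^*$, we have
\[
-\log p=\log r+t\log\abs{f'}+v\circ f-v.
\]
Since $p\leq1$, the function $v\circ f-v$ is bounded below. By Birkhoff's theorem and recurrence, it is then integrable with integral $0$. Hence $\log\abs{f'}$ is integrable, and
\begin{equation}\label{eqFree}
h_\mu-t\chi_\mu\geq\log r>0.
\end{equation}
Since $\mu$ is non-atomic, it gives no mass to attracting cycles. We apply Theorem~\ref{thmFacts}(i) to its ergodic components. By \eqref{eqFree}, we get $P(f,t)\geq\log r$, and so $r=e^{P(f,t)}$ by Lemma~\ref{lmAssumptions}. We also get that the components with positive entropy, and hence positive exponent, have positive total mass. By Theorem~\ref{thmFacts}(ii), the conical points have positive $m$-measure.

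\smallskip

\emph{Step 3: The spectral gap.} Let $\lambda$ be an eigenvalue with $\abs\lambda=r$, and let $\Pi_\lambda$ be its spectral projection. The eigenspace of the adjoint $\LL^*$ for $\lambda$ is spanned by the functionals $\psi\mapsto\int v\,\Pi_\lambda\psi\dd A$ with $v$ continuous. Taking residues in \eqref{eqDominate}, we see that each functional $m_1$ in this eigenspace satisfies $\abs{m_1(\phi)}\leq C\int\abs\phi\dd m$ for $\phi\in C^2$. By density, there is $q\in L^\infty(m)$ with $m_1(\psi)=\int q\psi^*\dd m$ on $\BB$. The equation $m_1\circ\LL=\lambda m_1$ now reads
\begin{equation}\label{eqEigen}
q\circ f=(\lambda/r)\,q\qquad m\text{-almost everywhere}.
\end{equation}

By Step 2 and the Besicovitch differentiation theorem, some conical point $x$ is a Lebesgue point of $q$ for $m$. Let $n_k$, $\rho_k$, and $\rho$ be as in the definition of a conical point, and put $c_k=(\lambda/r)^{n_k}q(x)$. By \eqref{eqJacobian}, \eqref{eqEigen}, and bounded distortion,
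\[
\int_{B(f^{n_k}(x),\rho)}\abs{q-c_k}\dd m\leq\frac{C}{m(B(x,\rho_k))}\int_{B(x,\rho_k)}\abs{q-q(x)}\dd m\longrightarrow0.
\]
Passing to a subsequence, we find a ball $B$ centered on $J(f)$ on which $q$ equals a constant $q_0$ almost everywhere. Then $q=(\lambda/r)^jq_0$ almost everywhere on $f^j(B)$. These open sets cover almost all of the sphere, and for large $j$ they contain $J(f)$. So either $q=0$, or $\lambda=r$ and $q$ is constant. Together with Step 1, this proves the assertions on the spectrum and on $\Pi$.

For $\phi\in C^2$, it follows that $r^{-n}\LL^n(\phi u)\to m(\phi u)u$ in $\BB$. By \eqref{eqDual} and Lemma~\ref{lmMeasure}(iv), the measure $\mu$ is mixing. It is ergodic with positive entropy, so it is carried by $J(f)$. By \eqref{eqFree}, it is an equilibrium state.

\smallskip

\emph{Step 4: Uniqueness.} Let $\phi\in C^2$ be real. By Lemma~\ref{lmBasic}(i), the operators $\LL_s\psi=\LL(e^{s\phi}\psi)$ depend analytically on $s$. For small real $s$, their spectral radius is $\abs{r(s)}$, where $r(s)$ is an analytic simple eigenvalue with $r(0)=r$ and
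\[
r'(0)=m(\LL(\phi u))=r\int\phi\dd\mu.
\]
Let $\nu$ be an ergodic equilibrium state. Then $h_\nu\geq P(f,t)>0$, so $\chi_\nu>0$. Since $\int\LL_s^n\one\dd A=\int e^{sS_n\phi}\abs{(f^n)'}^{2-t}\dd A$, Lemma~\ref{lmLower} gives
\[
\log\abs{r(s)}\geq\log r+s\int\phi\dd\nu,
\]
with equality at $s=0$. Differentiating, we get $\int\phi\dd\nu=\int\phi\dd\mu$. So $\nu=\mu$. Almost every ergodic component of an equilibrium state is an equilibrium state, and uniqueness follows.
\end{proof}

\section{Stability}\label{sctStability}

In this section, we prove Theorem~\ref{thmMain}. We first show that the spectral gap is locally uniform in the map. We then apply \eqref{eqCompare} with $n$ proportional to $\log(1/\delta)$.

Fix $t>0$ and $f\in\Rat_d$ with $P(f,t)>0$. Then $t<2$. Choose $\Lambda\geq4$ with $\abs{g'}\leq\Lambda$ for all $g$ near $f$, and then $\kappa\in(0,2-t]$ with $\Lambda^\kappa<e^{P(f,t)}$. The Assumptions hold for $f$ by Lemma~\ref{lmAssumptions}. We add a subscript $g$ to the objects of Theorem~\ref{thmGap} that belong to a map $g$.

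\begin{lemma}\label{lmUniform}
There are a compact neighborhood $\NN$ of $f$ and constants $C>0$ and $\vartheta\in(0,1)$ such that for each $g\in\NN$ the Assumptions hold, and
\[
\Lambda^\kappa\leq\vartheta r_g,\qquad\norm{\Pi_g}\leq C,\qquad\norm{m_g}\leq C,\qquad\norm{r_g^{-n}\LL_g^n-\Pi_g}\leq C\vartheta^n
\]
for all $n\geq0$.
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be small. By Theorem~\ref{thmGap} and \eqref{eqCompare}, we can choose first a large $N$ and then a small $\NN$ so that the operator $T_g=r_f^{-N}\LL_g^N$ satisfies $\norm{T_g-\Pi_f}<\epsilon$ for $g\in\NN$. We also require $(3/4)^{1/N}r_f>\Lambda^\kappa$.

The resolvent of the projection $\Pi_f$ is bounded on the set where $\abs z\geq1/4$ and $\abs{z-1}\geq1/4$. For small $\epsilon$, the resolvent of $T_g$ is uniformly close to it there. By contour integration, $T_g$ has one simple eigenvalue $e_g$ with $\abs{e_g-1}<1/4$, its spectral projection $\Pi'_g$ is within $C\epsilon$ of $\Pi_f$, and
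\[
\norm{T_g^j-e_g^j\Pi'_g}\leq C4^{-j}\qquad\text{for }j\geq0.
\]
So $r_g=\abs{e_g}^{1/N}r_f\geq(3/4)^{1/N}r_f$, and the Assumptions hold for $g$. By Theorem~\ref{thmGap}, $e_g=(r_g/r_f)^N$ and $\Pi'_g=\Pi_g$. Writing $n=jN+i$ with $0\leq i<N$ and using Proposition~\ref{propKey}(i), we get the last inequality of the lemma. Finally, $u_g=\Pi_g\one$ is close to $u_f\neq0$, so $\norm{m_g}=\norm{\Pi_g}/\norm{u_g}$ is bounded.
\end{proof}

To control the unbounded function $\log\abs{g'}$, we need the following estimate.

\begin{lemma}\label{lmBalls}
There are $C,\gamma>0$ such that $\mu_{g,t}(B(x,\epsilon))\leq C\epsilon^\gamma$ for all $g\in\NN$, $x\in\RS$, and $\epsilon>0$.
\end{lemma}

\begin{proof}
Put $B=B(x,\epsilon)$. By Lemma~\ref{lmUniform}, Lemma~\ref{lmMeasure}(iv), and the fact that $r_g>1$,
\[
\mu_{g,t}(B)\leq C\vartheta^n+\int_B\LL_g^n\one\dd m_g.
\]
By \eqref{eqLarge}, the function $\LL_g^n\one$ is a combination of at most $C\Lambda^{2n}$ atoms with bounded coefficients. We apply Lemma~\ref{lmAtoms}(i) to each of them and use Lemma~\ref{lmMeasure}(i) and (iv). This gives
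\[
\mu_{g,t}(B)\leq C\vartheta^n+C\Lambda^{2n}\big(\rho^{-C}\epsilon^t+\rho^{t/2}\big).
\]
For small $\epsilon$, take $\rho=\epsilon^{c_1}$ with $c_1>0$ small, and then $n=\lfloor c_2\log(1/\epsilon)\rfloor$ with $c_2>0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
We begin with (ii). By Lemma~\ref{lmUniform} and Theorem~\ref{thmGap}, each $g\in\NN$ has positive pressure $\log r_g$ and a unique equilibrium state. Let $g_1,g_2\in\NN$, with $\delta=\dist(g_1,g_2)>0$ small. We abbreviate the subscripts to $1$ and $2$, and assume $r_1\geq r_2$. Put
\[
n=\Big\lfloor\frac{\alpha\log(1/\delta)}{5\log\Lambda}\Big\rfloor,\qquad x=(r_2/r_1)^n\in(0,1].
\]
Then $\vartheta^n\leq C\delta^{\gamma_1}$ for some fixed $\gamma_1>0$. By \eqref{eqCompare},
\[
\norm{\LL_1^n-\LL_2^n}\leq C\Lambda^{\kappa n}\leq C\vartheta^nr_1^n.
\]
Dividing by $r_1^n$ and using Lemma~\ref{lmUniform}, we obtain
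\[
\norm{\Pi_1-x\Pi_2}\leq C\vartheta^n.
\]
Nonzero projections have norm at least $1$, so $x\geq c$. Squaring the two operators gives $\norm{\Pi_1-x^2\Pi_2}\leq C\vartheta^n$. Hence $x-x^2\leq C\vartheta^n$, and so $1-x\leq C\vartheta^n$. Therefore
\[
\abs{P(g_1,t)-P(g_2,t)}\leq C\delta^{\gamma_1},\qquad\norm{\Pi_1-\Pi_2}\leq C\delta^{\gamma_1}.
\]

For $\phi\in C^2$, the integral $\int\phi\dd\mu_{g,t}=m_g(\phi u_g)$ is the trace of the rank-one operator $\psi\mapsto\Pi_g(\phi\psi)$. The trace of an operator of rank at most two is bounded by twice its norm. So
\begin{equation}\label{eqWeak}
\Big|\int\phi\dd\mu_{g_1,t}-\int\phi\dd\mu_{g_2,t}\Big|\leq C\norm\phi_{C^2}\,\delta^{\gamma_1}.
\end{equation}
Smoothing a $1$-Lipschitz function at scale $\delta^{\gamma_1/2}$, we conclude that the Wasserstein distance is at most $C\delta^{\gamma_1/2}$.

Next we treat the Lyapunov exponent. Uniformly for $g\in\NN$, the quantity $\abs{g'(z)}$ is comparable to the product of the distances from $z$ to the $2d-2$ critical points of $g$. By Lemma~\ref{lmBalls}, the set $\{\abs{g'}<\epsilon\}$ has $\mu_{g,t}$-measure at most a constant times a fixed positive power of $\epsilon$. So there is $\gamma_2>0$ such that, for $\epsilon\in(0,1)$, the function $\ell_g=\frac12\log(\abs{g'}^2+\epsilon^2)$ satisfies
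\[
\int\big|\ell_g-\log\abs{g'}\big|\dd\mu_{g,t}\leq C\epsilon^{\gamma_2}.
\]
Moreover, $\norm{\ell_g}_{C^2}\leq C\epsilon^{-4}$, and $\norm{\ell_{g_1}-\ell_{g_2}}_\infty\leq C\epsilon^{-2}\delta$ by Cauchy's estimate. By \eqref{eqWeak}, the two exponents differ by at most
\[
C\big(\epsilon^{\gamma_2}+\epsilon^{-4}\delta^{\gamma_1}+\epsilon^{-2}\delta\big).
\]
We take $\epsilon$ to be a small power of $\delta$. Finally, the entropy equals $P+t\chi$, the dimension equals $t+P/\chi$, and $\chi\geq P/2$ is bounded below on $\NN$. This proves (ii).

\smallskip

We now prove (i). The pressure is Lipschitz in $t$, locally uniformly in the map. So it suffices to prove that $P^+(\cdot,t)$ is continuous for each fixed $t$. It is constant for $t=0$, and for $t>0$ it is continuous at maps with positive pressure by (ii). Suppose $P(f,t)\leq0$, and let $\epsilon\in(0,\log d)$. There is $t'\in(0,t)$ with $P(f,t')=\epsilon$. By monotonicity and (ii),
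\[
\limsup_{g\to f}P(g,t)\leq\lim_{g\to f}P(g,t')=\epsilon.
\]
So $P^+(\cdot,t)$ is continuous at $f$.

Maps with a non-persistent indifferent cycle are dense in the bifurcation locus \cite{MSS83}. The multiplier of such a cycle is an open function of the parameter, so maps $g$ with a parabolic cycle accumulate at each point of the bifurcation locus. The invariant measure on a parabolic cycle shows that $P(g,t)\geq0$. Together with the continuity of $P^+$, this gives the formula for the upper limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corDim}]
Let $h_0=\inf_kh_{\nu_k}$ and $t>\hyp f$. Then $P^+(f,t)=0$. By Theorem~\ref{thmFacts}, we have $\chi_{\nu_k}\geq h_0/2$ and
\[
\dim\nu_k=t+\frac{h_{\nu_k}-t\chi_{\nu_k}}{\chi_{\nu_k}}\leq t+\frac{2P^+(g_k,t)}{h_0}.
\]
The right side tends to $t$ by Theorem~\ref{thmMain}(i).
\end{proof}

\section{Parameter space}\label{sctParameter}

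In this section, we prove Theorem~\ref{thmParam} from a local upper bound and a local lower bound, and then apply it to the Mandelbrot set. We keep the notation of that theorem. We fix $t\in(0,2)$ and $\lambda_0\in\Omega$, and write $f=f_{\lambda_0}$.

The upper bound requires no comparison between derivatives in the parameter and in the dynamical variable, because Lemma~\ref{lmGrowth} applies to all disks.

\begin{lemma}\label{lmUpper}
For each $\epsilon>0$ there are a neighborhood $U$ of $\lambda_0$ and a constant $C$ such that for all $n$,
\[
\int_U\abs{\xi_n'}^{2-t}\dd^2\lambda\leq Ce^{n(P^+(f,t)+\epsilon)}.
\]
\end{lemma}

\begin{proof}
Choose $t'\in(0,t]$ with $0<P(f,t')\leq P^+(f,t)+\epsilon/2$. All our squares have side at most $1$, so $W_t\leq W_{t'}$. We apply Lemma~\ref{lmAssumptions}, Theorem~\ref{thmGap}, and Lemma~\ref{lmGrowth} with $t'$ in place of $t$. This gives $N\geq1$ such that for all disks $\tau$,
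\[
4W_t(f^N\circ\tau)\leq K,\qquad\text{where }K=e^{N(P^+(f,t)+\epsilon)}.
\]

By the chain rule, there is $\delta>0$ with the following property. If $\tau$ is a disk and $\theta\colon D_2\to D(\lambda_0,\delta)$ is affine, then the map
\begin{equation}\label{eqSkew}
g(\zeta)=f_{\theta(\zeta)}^N(\tau(\zeta))
\end{equation}
satisfies $\abs{g'}\leq\abs{(f^N\circ\tau)'}+1$ on $D_2$. Cutting each square of an admissible partition for $f^N\circ\tau$ into four therefore gives an admissible partition for $g$. Hence $W_t(g)\leq K$.

Now let $\theta(\zeta)=\lambda_0+\delta'\zeta$, with $\delta'\leq\delta/2$ so small that $\xi_j\circ\theta$ is a disk for $0\leq j<N$. If $Q$ belongs to an admissible partition for $\xi_n\circ\theta$, then $(\xi_{n+N}\circ\theta)_Q$ has the form \eqref{eqSkew}, with the disk $(\xi_n\circ\theta)_Q$ and the affine map $\theta_Q$. Thus
\[
W_t(\xi_{n+N}\circ\theta)\leq K\,W_t(\xi_n\circ\theta).
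\]
By induction and \eqref{eqWIntegral}, the lemma holds with $U=\theta(Q_0)$.
\end{proof}

For Corollary~\ref{corM}, we need to control the values of $\xi_n$ in the lower bound.

\begin{lemma}\label{lmLowerParam}
Suppose $\lambda_0\in\Act$ and $P(f,t)>0$. For each $\epsilon>0$ there is $\rho>0$ with the following property. If $U\subseteq\Omega$ is a neighborhood of $\lambda_0$, and $V\subseteq\RS$ is a Borel set with $\inf_{x\in J(f)}A(V\cap B(x,\rho))>0$, then
\[
\liminf_{n\to+\infty}\frac1n\log\int_{U\cap\xi_n^{-1}(V)}\abs{\xi_n'}^{2-t}\dd^2\lambda\geq P(f,t)-4\epsilon.
\]
\end{lemma}

\begin{proof}
By Zalcman's lemma \cite{Za75}, there are integers $k_i$ and affine maps $\theta_i$ tending to the constant $\lambda_0$ such that $\xi_{k_i}\circ\theta_i$ converges locally uniformly on $\C$ to a nonconstant meromorphic function $g$. By Picard's theorem, $g(D_R)$ meets $J(f)$ for some $R$. After adding a fixed integer $l$ to the $k_i$ and replacing $g$ by $f^l\circ g$, we may assume $g(D_R)\supseteq J(f)$. By Hurwitz's theorem and compactness, there is $\eta_0>0$ such that the following holds:
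\begin{itemize}
\item[($*$)] If $\widetilde g,y\colon D_{R+1}\to\RS$ are holomorphic, $\widetilde g$ is within $\eta_0$ of $g$, and $y$ is within $\eta_0$ of a point of $J(f)$, then $\widetilde g(\zeta)=y(\zeta)$ for some $\zeta\in D_{R+1}$.
\end{itemize}

By Theorem~\ref{thmFacts}(iii), there is an expanding set $X$ on which the pressure of $-t\log\abs{f'}$ exceeds $P(f,t)-\epsilon$. Choose $\eta<\eta_0$ so small that two conditions hold. First, for all large $n$ there are $(n,3\eta)$-separated sets $E_n\subseteq X$ with
\begin{equation}\label{eqSeparated}
\sum_{x\in E_n}\abs{(f^n)'(x)}^{-t}\geq e^{n(P(f,t)-2\epsilon)}.
\end{equation}
Second, $\abs{f_\lambda'(z)}\leq e^\epsilon\abs{f'(x)}$ whenever $x\in X$, $\sigma(z,x)<\eta$, and $\abs{\lambda-\lambda_0}<\eta$. Let $\rho$ be given by Lemma~\ref{lmShadow}.

Given $U$, fix $i$ so large that $\xi_{k_i}\circ\theta_i$ is within $\eta_0$ of $g$ on $D_{R+1}$, the closure of $\Delta=\theta_i(D_{R+1})$ lies in $U\cap D(\lambda_0,\eta)$, and Lemma~\ref{lmShadow} applies to $f_\lambda$ for all $\lambda\in\Delta$. Write $k=k_i$.

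Let $x\in E_n$ and $w\in B(f^n(x),\rho)$. By ($*$), there is $\lambda\in\Delta$ with $\xi_k(\lambda)=I_{f_\lambda,x,n}(w)$. Then $\xi_{k+n}(\lambda)=w$, and $\xi_{k+j}(\lambda)$ is within $\eta$ of $f^j(x)$ for $0\leq j\leq n$. In particular, different points $x\in E_n$ give different parameters. At such a parameter,
\[
\abs{\xi_{k+j+1}'}\leq e^\epsilon\abs{f'(f^j(x))}\,\abs{\xi_{k+j}'}+C\qquad\text{for }0\leq j<n.
\]
Since $\abs{\xi_k'}$ is bounded on $\Delta$, and $\abs{(f^j)'}\geq c$ on $X$ for all $j$, it follows that
\[
\abs{\xi_{k+n}'(\lambda)}\leq C(n+1)e^{\epsilon n}\abs{(f^n)'(x)}.
\]
By a change of variables,
\begin{align*}
\int_{U\cap\xi_{k+n}^{-1}(V)}\abs{\xi_{k+n}'}^{2-t}\dd^2\lambda
&=\int_V\sum_{\lambda\in U\cap\xi_{k+n}^{-1}(w)}\abs{\xi_{k+n}'(\lambda)}^{-t}\dd A(w)\\
&\geq c\,(n+1)^{-t}e^{-t\epsilon n}\sum_{x\in E_n}\abs{(f^n)'(x)}^{-t}.
\end{align*}
Now we use \eqref{eqSeparated} and $t<2$.
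\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmParam}]
By Theorem~\ref{thmMain}(i), the maximum exists and equals the supremum over $\Act\cap U$. Near a parameter outside $\Act$, the derivatives $\abs{\xi_n'}$ are uniformly bounded by Marty's theorem. Near a parameter in $\Act$, Lemma~\ref{lmUpper} applies. Covering $\overline U$ by finitely many such neighborhoods gives the upper bound. The lower bound is trivial if the maximum is $0$. Otherwise it follows from Lemma~\ref{lmLowerParam} with $V=\RS$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corM}]
We take $a(c)=c$, so that $\Act=\partial M$. By \cite{Sh98}, the hyperbolic dimension of $f_c$ has supremum $2$ over $c\in\partial M$. By this and Theorem~\ref{thmMain}(i), the function $c\mapsto P(f_c,t)$ attains a positive maximum $P_*$ on $\partial M$, say at $c_0$.

We recall some facts from \cite{DH84}. The Green function $G_c(z)$ of the filled Julia set of $f_c$ is jointly continuous. The B\"ottcher coordinate $\varphi_c(z)$ is jointly holomorphic, and injective in $z$, on the set $\{G_c(z)>G_c(0)\}$. The map $\Phi=\Psi^{-1}$ satisfies
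\begin{equation}\label{eqBottcher}
\varphi_c(\xi_n(c))=\Phi(c)^{2^n}\qquad\text{for }c\notin M.
\end{equation}

For $0<a_1<a_2$, consider the rings
\[
R_n=\{c\mid a_1\leq G_c(\xi_n(c))\leq a_2\}=\{c\notin M\mid a_1\leq2^n\log\abs{\Phi(c)}\leq a_2\}.
\]
For large $n$ and $c\in R_n$, the pair $(c,\xi_n(c))$ lies in a fixed compact subset of the domain of the B\"ottcher coordinate. Differentiating \eqref{eqBottcher} in $c$, we find that $1+\abs{\xi_n'}$ is comparable to $1+2^n\abs{\Phi'}$ on $R_n$. Here $\Phi'$ and $\Psi'$ are Euclidean derivatives. Put $H(\varrho)=\int_0^{2\pi}\abs{\Psi'(\varrho e^{i\vartheta})}^t\dd\vartheta$. By a change of variables and the Koebe distortion theorem,
\[
\int_{R_n}\abs{\Phi'}^{2-t}\dd^2c=\int_{\Phi(R_n)}\abs{\Psi'}^t\dd^2w\asymp2^{-n}H(1+2^{-n}),
\]
where $\asymp$ denotes comparability with constants independent of $n$. Therefore
\begin{equation}\label{eqRing}
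1+\int_{R_n}\abs{\xi_n'}^{2-t}\dd^2c\asymp1+2^{n(1-t)}H(1+2^{-n}).
\end{equation}
In particular, the upper and lower exponential growth rates of the left side do not depend on $a_1$ and $a_2$. By Theorem~\ref{thmParam} with $U=D_3$, the upper rate is at most $P_*$.

For the lower rate, let $\epsilon>0$, and take $\rho$ from Lemma~\ref{lmLowerParam} at $c_0$. The set $J(f_{c_0})$ is compact and is the boundary of $\{G_{c_0}>0\}$. So for small $a_1$ and large $a_2$, the compact set
\[
V=\{z\in\C\mid 2a_1\leq G_{c_0}(z)\leq a_2/2\}
\]
satisfies the hypothesis of that lemma. If $U$ is a small enough neighborhood of $c_0$, then $U\cap\xi_n^{-1}(V)\subseteq R_n$ for all $n$. Hence the lower rate is at least $P_*-4\epsilon$.

Both sides of \eqref{eqRing} thus grow at the exact rate $P_*>0$, which gives
\[
\lim_{n\to+\infty}\frac{\log H(1+2^{-n})}{n\log2}=t-1+\frac{P_*}{\log2}.
\]
By the Koebe distortion theorem, $H(\varrho)\asymp H(1+2^{-n})$ for $2^{-n-1}\leq\varrho-1\leq2^{-n}$. The corollary follows.
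\end{proof}

\end{document}
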